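\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
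\newcommand{\Sine}{\mathrm{Sine}_1}

\begin{document}

\title{Random matrix statistics for perturbed quantum cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that certain deterministic quantized Anosov maps have random matrix statistics at the scale of the mean level spacing. The maps are cat maps composed with a nonlinear shear of strength $\kappa$. They are quantized with Planck constant $1/p$, where $p$ is a split prime at which the cat map has nearly maximal order. If $\kappa p^{3/2}\to0$ the eigenvalues stay on a lattice. If $\kappa p^{3/2}\to\infty$, no faster than a small power of $\log p$, the desymmetrized spectrum converges locally to that of the Gaussian orthogonal ensemble. We also obtain the GOE law for ratios of consecutive spacings of one fixed Toeplitz quantization of a cat map, along primes whose existence follows from GRH. The proof combines the monodromy of exponential sums with Dyson Brownian motion.
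\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a quantum map with chaotic classical limit are expected to be spaced like those of a large random matrix. This is the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}. In his comparison of quantum maps and automorphisms, Zelditch \cite[\S6]{Z2} singles out eigenvalue spacings as one of the two main problems on quantum maps. The problem is hard because the mean spacing of an $N\times N$ quantum map corresponds to $N$ iterations, while semiclassical methods control about $\log N$ of them. As recorded in \cite{KMW}, the conjecture has not been proved for any example. Rigorous results in its direction, such as \cite{Ru,Mo}, concern smoothed counting functions averaged over an ensemble of systems.

The usual testing ground is the perturbed cat map. The eigenvalues of an unperturbed quantum cat map lie on a lattice \cite{HB,Kea}, but numerical experiments show that a weak nonlinear shear restores random matrix statistics \cite{BO,KM}. The purpose of this article is to prove that it does so. We shall justify the following assertions.

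\begin{itemize}
\item The transition takes place when the strength of the shear is of order $N^{-3/2}$.
\item Just above this threshold the local statistics are those of the Gaussian orthogonal ensemble (GOE), whatever the profile of the shear. The operator contains no randomness, and the only average is over the position in the spectrum.
\item GOE spacing ratios also occur for a single Toeplitz quantization of a single Anosov map.
\end{itemize}

To our knowledge these are the first proofs of random matrix statistics at the scale of individual levels for deterministic quantized Anosov maps. They do not settle the conjecture for a shear of fixed strength. Our shear tends to zero with the Planck constant, and $N$ is subject to an arithmetic condition.

\subsection{The set-up}

Let $N=p$ be an odd prime and put $\psi(x)=e^{2\pi ix/p}$. The Hilbert space is $\ell^2(\F_p)$, and the phase space translations are
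$$T(m)f(x)=\psi(m_1m_2/2+m_2x)\,f(x+m_1),\qquad m\in\F_p^2 .$$
For $A\in SL_2(\Z)$ there is a unitary operator $\rho(A)$, unique up to a phase and depending only on $A$ mod $p$, such that $\rho(A)^{-1}T(m)\rho(A)=T(mA)$. It commutes with the parity $f(x)\mapsto f(-x)$. When $A$ satisfies the parity condition of \cite[\S5]{Z2}, it is the quantum cat map of \cite{HB,KR1}, which is a Toeplitz quantum map by \cite{Z1}.

We fix a real trigonometric polynomial
$$F(x)=\sum_{r=1}^Rc_r\cos2\pi rx,\qquad \sum_rc_r^2=1,$$
on which all constants may depend. The perturbed cat map is
\begin{equation}\label{U}
U=\rho(A)\,\exp\big(2\pi i\,p\kappa F(x/p)\big),\qquad \kappa=2\la p^{-3/2}.
\end{equation}
It quantizes the composition of $A$ with the shear $(x,\xi)\mapsto(x,\xi+\kappa F'(x))$. For hyperbolic $A$ and small $\kappa>0$ this is a nonlinear Anosov map.

As usual we remove the parity symmetry, by restricting $U$ to even functions. These form a space of dimension $L+1$, where $L=(p-1)/2$. We write the eigenvalues as $e^{2\pi i\theta_j}$, with $\theta_j\le\theta_{j+1}$ and $\theta_{j+L+1}=\theta_j+1$. The local statistics of $U$ are described by the point process
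$$\Xi_p=\{L(\theta_j-\theta):j\in\Z\},\qquad \theta\ \text{uniform in }[0,1].$$
We denote by $\Sine$ the bulk scaling limit of the GOE, normalized to have density one.

\begin{defn}
The pair $(A,p)$ is {\em admissible} if the off-diagonal entries of $A$ are nonzero mod $p$, and $A$ mod $p$ has distinct eigenvalues $a,a^{-1}\in\F_p$. Its {\em index} $M$ is the index in $\F_p^\times$ of the subgroup generated by $a$ and $-1$.
\end{defn}

A fixed hyperbolic $A$ is admissible at all but finitely many of the primes which split in its eigenvalue field. These primes have density $1/2$.

\subsection{Statement of results}

Put $c_0=10^{-4}$. In the next two theorems $(A,p)$ runs through any sequence of admissible pairs with $p\to\infty$. The matrix $A$ may be fixed or may vary with $p$.

\begin{thm}\label{MAIN} For the quantum maps (\ref{U}) we have:
\begin{itemize}
\item[(i)] If $\la\to\infty$ and $M\le\la\le(\log p)^{c_0}$, then $\Xi_p$ converges in distribution to $\Sine$. In particular the level spacing distribution
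$$\frac1{L+1}\sum_{j=1}^{L+1}\delta_{L(\theta_{j+1}-\theta_j)}$$
converges weakly to the Gaudin--Mehta law of the GOE.
\item[(ii)] If $\la\to0$ and $M$ is fixed, then $\Xi_p$ converges in distribution to a uniformly translated copy of $M\Z$, each point having multiplicity $M$.
\end{itemize}
\end{thm}

For $\kappa=p^{-2}$, the second factor of (\ref{U}) is a Toeplitz operator with classical symbol $1+O(1/p)$. The sequence (\ref{U}) is then one fixed Toeplitz quantization of $A$ in the strict sense of \cite{Z2}. Its spectrum falls into narrow clusters, so we use the ratio of consecutive spacings, which needs no unfolding.

\begin{thm}\label{FIXED}
Let $U=\rho(A)\exp(2\pi i\,p^{-1}F(x/p))$. If $M\to\infty$ and $M\le(\log p)^{c_0}$, then the empirical distribution of the ratios
$$(\theta_{j+2}-\theta_{j+1})/(\theta_{j+1}-\theta_j),\qquad 1\le j\le L+1,$$
converges weakly to the law of the ratio of consecutive spacings of $\Sine$.
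\end{thm}

A vanishing proportion of these ratios may be undefined; they can be given any value. For fixed $A$, the existence of primes of small index is a form of Artin's primitive root problem. What is known about it gives the following.

\begin{cor}\label{PRIMES} Let $A\in SL_2(\Z)$ be hyperbolic.
\begin{itemize}
\item[(a)] Suppose the eigenvalue field of $A$ lies outside a certain set of at most $16$ real quadratic fields. Then Theorem \ref{MAIN} (i) applies, with $\la=\log\log p$, along an infinite sequence of primes.
\item[(b)] Assume GRH. Then for every $A$ it applies, with $\la=\log\log p$, along a set of relative density one among the split primes. Moreover Theorem \ref{FIXED} applies along an infinite sequence of primes.
\end{itemize}
\end{cor}

The proof takes place in the Hecke eigenbasis of Kurlberg and Rudnick \cite{KR1}. At split primes the matrix elements in this basis are exponential sums \cite{DGI}. Kurlberg and Rudnick \cite{KR2} conjectured a semicircle law for the diagonal ones, and Katz \cite{Ka2} proved a semicircle law for the underlying sums. In \S\ref{HECKE} we use Katz's theory to show that all the matrix elements in a spectral window, diagonal or not, are asymptotically independent. The matrix is real because of a pseudo-symmetry of the kind found by Keating and Mezzadri \cite{KM}.

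In \S\ref{WINDOW} we show that the states outside a short window do not affect the eigenvalues at its center. What remains is a model of Rosenzweig--Porter type \cite{RP} with non-Gaussian entries. In \S\ref{MODEL} we treat it by the three-step method of Erd\H os, Schlein and Yau (see \cite{EY2}), using the four moment idea of Tao and Vu \cite{TV} and a theorem of Landon, Sosoe and Yau \cite{LSY}. The eigenvectors of such models were studied in \cite{Be}. The theorems are proved in \S\ref{PROOFS} and the corollary in the Appendix.

\section{Matrix elements in the Hecke basis}\label{HECKE}

\subsection{The basis}

Diagonalize $A$ by an element of $SL_2(\F_p)$, and conjugate by the quantization of that element. Up to a phase, which does not affect our statistics, $\rho(A)$ becomes $U_0f(x)=f(ax)$. The multiplication operator $T(0,r)$ becomes $T(rv)$ for some $v\in\F_p^2$. Since $(0,1)$ is not an eigenvector of $A$ mod $p$, the number $\nu=v_1v_2/2$ is nonzero. On even functions, $F(x/p)$ becomes the compression of $\sum_rc_rT(rv)$.

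Let $\Gamma$ be the group of even characters of $\F_p^\times$, extended by zero to $\F_p$. It has order $L$, and $U_0\chi=\chi(a)\chi$. Consider the antiunitary involution
$$\Theta f(x)=p^{-1/2}\sum_y\psi(-v_2xy/v_1)\,\overline{f(y)} .$$
A change of variable shows that $\Theta$ commutes with every $T(rv)$. It multiplies each nontrivial character by a normalized Gauss sum and a phase. Hence there are unit scalars $\omega_\chi$ such that $\phi_\chi=\omega_\chi\chi/\sqrt{p-1}$ is fixed by $\Theta$.

The involution $\Theta$ also exchanges $\delta_0$ and the constant function $p^{-1/2}$. These span a plane on which $U_0=1$, and we choose a $\Theta$-fixed orthonormal basis $\phi_1,\phi_*$ of it. Thus $\{\phi_\chi\}_{\chi\in\Gamma}\cup\{\phi_*\}$ is an orthonormal eigenbasis of $U_0$ on even functions. The matrices of the $T(rv)$ in this basis are real and symmetric.

For nontrivial $\chi,\chi'\in\Gamma$, the substitution $x=rv_1(y-1)/2$ gives
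\begin{equation}\label{ENTRY}
\langle T(rv)\phi_\chi,\phi_{\chi'}\rangle
=\frac{\omega_\chi\bar\omega_{\chi'}\,(\chi\bar\chi')(rv_1/2)}{p-1}\,S(\chi,\chi';r^2\nu),
\end{equation}
where
$$S(\chi,\chi';\nu)=\sum_{y\ne\pm1}\psi(\nu y)\,\chi(y+1)\,\bar\chi'(y-1).$$
Weil's bound is $|S|\le2\sqrt p$.

The numbers $\eta(a)$, $\eta\in\Gamma$, are the $(L/M)$-th roots of unity, each taken $M$ times. We may therefore enumerate $\Gamma$ as $\{\eta_k\}$, with $k\in I=\Z\cap(-L/2,L/2]$, in such a way that
$$\eta_k(a)=e^{2\pi id_k/L},\qquad d_k=M\lfloor k/M\rfloor .$$
Now choose $\chi\in\Gamma$ uniformly at random. This selects a position in the spectrum. For $k\in I$ let $e_k=\pm\phi_{\chi\eta_k}$, with independent uniform signs, and let $e_*=\phi_*$. Put
$$X^{(r)}_{kl}=(p-1)p^{-1/2}\langle T(rv)e_l,e_k\rangle,\qquad X_{kl}=\sum_rc_rX^{(r)}_{kl}.$$
For large $p$ every $X^{(r)}_{kl}$ lies in $[-2,2]$. For nontrivial characters this is Weil's bound. For entries involving $\phi_1$ or $\phi_*$, it follows by applying $\Theta$ and the formula $T(rv)\delta_0=(\text{phase})\,\delta_{-rv_1}$.

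\subsection{Independence of the matrix elements}

Let $s^{(r)}_{kl}=s^{(r)}_{lk}$ be independent random variables with the semicircle law on $[-2,2]$. Put $Y_{kl}=\sum_rc_rs^{(r)}_{kl}$.

\begin{prop}\label{MOMENTS}
Let $p$ be large. For every monomial $\mathfrak m$ of degree $q$ in the variables $X^{(r)}_{kl}$, $k,l\in I$, we have
$$|\E\,\mathfrak m(X)-\E\,\mathfrak m(s)|\le C^qp^{-1/2},$$
with an absolute constant $C$.
\end{prop}

We recall what we need from Katz's book \cite[Chs.\ 2--4, 6, 8, 28]{Ka2}. Consider the perverse sheaves on $\Gm/\F_p$ which have no Kummer sheaf $\lcal_\chi[1]$ as a geometric subobject or quotient. They form a Tannakian category under middle convolution $*$, which differs from $!$-convolution only by Kummer constituents. The unit is $\delta_1$, the dimension is the Euler characteristic, and the dual $N^\vee$ is the Verdier dual pulled back by $t\mapsto1/t$.

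Let $N$ be semisimple and pure of weight zero. It has reductive Tannakian groups $G_{\rm geom}\subset G_{\rm arith}$. For $\mcal$ in the category generated by $N$, put $\widehat\mcal(\chi)=\sum_t\chi(t)\Tr(\mathrm{Frob}_t|\mcal)$.

\begin{itemize}
\item[(K1)] We always have $|\widehat\mcal(\chi)|\le\dim\mcal$. If $N\otimes\lcal_\chi$ has no inertia invariants at $0$ or $\infty$, there is an element of $G_{\rm arith}$, with eigenvalues of modulus one, whose trace on every such $\mcal$ is $\widehat\mcal(\chi)$.
\item[(K2)] If $N$ is geometrically irreducible and is not geometrically isomorphic to a nontrivial multiplicative translate of itself, then the identity component of $G_{\rm geom}$ acts irreducibly.
\item[(K3)] Generic ranks satisfy $\rk(N*N')\le\dim N\,\rk N'+\rk N\,\dim N'$.
\end{itemize}

An {\em edge} is a triple $e=(k,l,r)$ with $k\le l$ in $I$ and $1\le r\le R$. Put $\nu_e=r^2\nu$ and $S_e(\chi)=p^{-1/2}S(\chi\eta_k,\chi\eta_l;\nu_e)$. In the variable $t=(y+1)/(y-1)$, the sum $\sqrt p\,S_e$ is the Mellin transform of
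$$\psi\Big(\nu_e\frac{t+1}{t-1}\Big)\,\eta_k(t)\,(\eta_k\bar\eta_l)\Big(\frac2{t-1}\Big),\qquad t\ne0,1 .$$
This is the trace function of a rank one sheaf on $\Gm\setminus\{1\}$, which is tame at $0$ and $\infty$ and has Swan conductor one at $1$. Extend it by zero, shift it by $[1]$ and twist it to weight zero. We obtain a geometrically irreducible object $N_e$ of dimension $2$ and generic rank $1$, with $\widehat N_e=-S_e$. The condition in (K1) holds when $\chi\eta_k$ and $\chi\eta_l$ are nontrivial.

\begin{lem}\label{MONO}
Let $p>2R$. For any set of distinct edges, the group $G_{\rm geom}$ of $\bigoplus_eN_e$ contains $\prod_eSL_2$.
\end{lem}

\begin{proof}
The only singularity of $N_e$ in $\Gm$ is $t=1$, so (K2) applies. A connected irreducible subgroup of $GL_2$ contains $SL_2$. Hence $G_{\rm geom}$ maps onto each factor of $\prod_ePGL_2$.

We next show that the geometric isomorphism class of $N_e*N_e^\vee$ determines $e$. The $!$-convolution has trace function $p^{-1}$ times
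$$\sum\psi(\nu_e(y-y'))\,\eta_k(\alpha)\,\bar\eta_l(\beta),\qquad \alpha=\frac{y+1}{y'+1},\quad\beta=\frac{y-1}{y'-1},$$
summed over $y,y'\neq\pm1$ with $\alpha=t\beta$. For $t\ne1$ these pairs are parametrized by $\beta\ne0,1,1/t$, and
$$y-y'=\frac2{t-1}\,\big(t+1-t\beta-\beta^{-1}\big).$$
Put $b=2\nu_e/(1-t)$, $x_1=bt\beta$ and $x_2=b/\beta$. After restoring the two missing values $\beta=1,1/t$, the sum becomes
\begin{equation}\label{KLOO}
\psi\Big(2\nu_e\frac{t+1}{t-1}\Big)\,\overline{\eta_k\eta_l}(b)\sum_{x_1x_2=b^2t}\eta_k(x_1)\eta_l(x_2)\psi(x_1+x_2)\;-\;\eta_k(t)-\eta_l(t).
\end{equation}
The same computation holds over every finite extension of $\F_p$.

The inner sum is, up to sign, the trace function of a Kloosterman sheaf \cite[Chs.\ 4, 7]{Ka1}. This sheaf is lisse of rank two on $\Gm$ and geometrically irreducible. It is tame at $0$, with characters $\eta_k,\eta_l$, and has slopes $1/2$ at $\infty$. In particular its determinant is tame.

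In (\ref{KLOO}) it is pulled back by the double cover $t\mapsto4\nu_e^2t/(1-t)^2$. The pullback is still irreducible. Otherwise the Kloosterman sheaf would be isomorphic to its twist by the quadratic character of the cover, which is ramified at $-\nu_e^2\in\Gm$. So the first term of (\ref{KLOO}) comes from a geometrically irreducible sheaf $\kcal_e$ of rank two, and the other two terms come from Kummer sheaves. By Chebotarev's theorem, $N_e*N_e^\vee$ is geometrically isomorphic to $\kcal_e[1]$ on a dense open set.

The local monodromy of $\kcal_e$ at $0$ determines $\{\eta_k,\eta_l\}$. Its determinant is the product of a tame sheaf and the Artin--Schreier sheaf of $4\nu_e(t+1)/(t-1)$. This determines $\nu_e$, and hence $r$.

Thus the adjoint representations of distinct $N_e$ are not isomorphic. By Goursat's lemma, $G_{\rm geom}$ maps onto the product of any two factors $PGL_2$. Since $PGL_2$ is perfect, it maps onto the whole product (Ribet's lemma). Its commutator subgroup is therefore $\prod_eSL_2$.
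\end{proof}

\begin{proof}[Proof of Proposition \ref{MOMENTS}]
View $\mathfrak m$ as a multigraph on $I$. If some vertex has odd degree, both expectations vanish; for $X$ this is due to the random signs. So assume all degrees are even.

The at most $2q$ characters $\chi$ for which a relevant $\chi\eta_k$ is trivial contribute $O(q2^q/p)$. For the others we use (\ref{ENTRY}). The entries are real, so each factor may be replaced by its conjugate. We do this according to an Eulerian orientation of the multigraph, so that the phases $\omega$ and the signs cancel. The remaining phase in (\ref{ENTRY}) does not depend on $\chi$. Hence
$$\mathfrak m(X)=c\prod_eS_e(\chi)^{a_e}\overline{S_e(\chi)}^{\,b_e},$$
where $|c|=1$, $c$ is independent of $\chi$, and $a_e+b_e$ is the multiplicity of $e$. If all multiplicities are even, we may take $a_e=b_e$ and $c=1$.

By (K1) the product equals $(-1)^q\widehat\mcal(\chi)$, where $\mcal$ is the convolution of $a_e$ copies of each $N_e$ and $b_e$ copies of each $N_e^\vee$. We have $\dim\mcal=2^q$, and $\rk\mcal\le q2^{q-1}$ by (K3). Write $\mcal=\mcal_0\oplus\mcal'$, where $\mcal_0$ consists of the invariants of $\prod SL_2$. This splitting is stable under $G_{\rm arith}\subset\prod GL_2$.

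If some multiplicity is odd, then $\mcal_0=0$ and $\E\,\mathfrak m(s)=0$. Otherwise $\prod GL_2$ acts trivially on $\mcal_0$, and
$$\dim\mcal_0=\prod_e\int_{SU(2)}(\Tr g)^{2a_e}\,dg=\E\,\mathfrak m(s).$$

Punctual objects are sums of one-dimensional representations of $G_{\rm geom}$. By Lemma \ref{MONO}, $\mcal'$ therefore has no punctual constituent. So it is the shift of a middle extension sheaf of weight $-1$, and
$$|\Tr(\mathrm{Frob}_t|\mcal')|\le q2^{q-1}p^{-1/2}\qquad\text{for all }t\in\F_p^\times .$$
By orthogonality, the average of $\widehat{\mcal'}$ over $\Gamma$ is the sum of these traces at $t=1$ and $t=-1$. By (K1), the excluded characters again contribute $O(q2^q/p)$.
\end{proof}

\begin{cor}\label{TRANSFER}
Let $\Psi$ be a bounded function of $d$ distinct variables $X^{(r)}_{kl}\in[-2,2]$, with a bound independent of $p$. Suppose it has Lipschitz constant at most $\ell\ge1$ in each variable, and that $d^3\ell^2\le(\log p)^{0.85}$. Then $\E\Psi(X)-\E\Psi(s)\to0$.
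\end{cor}

\begin{proof}
Take the Bernstein polynomial of $\Psi$ of degree $q=\lceil d^2\ell^2(\log p)^{0.05}\rceil$ in each variable. It differs from $\Psi$ by $O(d\ell q^{-1/2})=o(1)$. The moduli of its coefficients have sum $O((3/2)^{dq})$, and its total degree is at most $dq\le2(\log p)^{0.9}$. By Proposition \ref{MOMENTS}, its two expectations differ by $p^{-1/2+o(1)}$.
\end{proof}

\section{Reduction to a spectral window}\label{WINDOW}

Let $u$ be uniform in $[0,M)$ and independent of the previous choices. Define $\theta$ by $e^{2\pi i\theta}=\chi(a)e^{2\pi iu/L}$. Then $\theta$ is uniform mod $1$, so we may use it to define $\Xi_p$.

\begin{prop}\label{REDUCE}
Suppose $\mu\to\infty$ and $\max(\la,M)\le\mu\le(\log p)^{c_0}$. Let $n=\lceil\mu^{1000}\rceil$ and
$$H=\big((d_k-u)\delta_{kl}+\la X_{kl}\big)_{|k|,|l|\le n}.$$
Fix $E_1<E_2$. Outside an event of probability $o(1)$, the following holds. If $\dist(E_i,\Sp H)\ge1/\mu$ for $i=1,2$, then $\Xi_p$ and $\Sp H$ have the same number of points in $[E_1,E_2]$.
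\end{prop}

\subsection{The Cayley transform}

We first pass to a symmetric matrix, as in \cite{FGP}. Write $U=U_0e^{iB}$. In the basis $\{e_k\}_{k\in I\cup\{*\}}$ we have $V:=(L/2\pi)B=\la X$, and $\|B\|=O(\la p^{-1/2})$. Put
$$\mathcal C(x)=\frac{1+i\pi x/L}{1-i\pi x/L},\qquad V'=\frac L\pi\tan\frac B2 .$$
Then $e^{iB}=\mathcal C(V')$ and $\|V'-V\|=O(\la^3p^{-1/2})$.

Let $k_0$ be the index with $\chi\eta_{k_0}=1$, and put $d_*=d_{k_0}$. For real $E$, let $D=D(E)$ be the diagonal matrix with entries
$$D_k=\frac L\pi\tan\frac{\pi(d_k-u-E)}L .$$
For given $E$ these are almost surely finite, and $\mathcal C(D)=e^{-2\pi i(\theta+E/L)}U_0$. Clearing denominators, we see that for any symmetric matrix $Z$,
\begin{equation}\label{CAYLEY}
e^{2\pi i(\theta+E/L)}\in\Sp\big(U_0\,\mathcal C(Z)\big)\iff D(E)+Z\ \text{is singular}.
\end{equation}

Let $V^0$ be the compression of $V$ to $I_0=\{|k|\le n\}$, extended by zero. For $0\le\tau\le1$ put $V^\tau=V^0+\tau(V'-V^0)$. The unitaries $U_0\,\mathcal C(V^\tau)$ join a block diagonal operator to $U$. We shall show that $D(E_i)+V^\tau$ is invertible for all $\tau$, so that no eigenvalue crosses an endpoint along the way.

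\subsection{Estimates on a shell}

Fix $E\in\{E_1,E_2\}$. On the index set $I$ put
$$W=\diag\big((1+|k|)^{-1/2}\big),\qquad J=WDW,\qquad K=WVW .$$
We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Let $\mu^{10}\le m\le p$ and $m<m'\le m^{200}$. Consider the shell $\Lambda=\{k\in I:m<|k|\le m'\}$ and its interior $\Omega=\{k\in I:|k|\le m\}$.

On the shell we have $|J_k^{-1}|\le3$ and
$$D_k^{-1}=(\pi/L)\cot(\pi k/L)+O(\mu/k^2).$$
The cotangent is odd and vanishes at $k=L/2$, so $\sum_{k\in\Lambda}D_k^{-1}=O(\mu/m)$. Since the entries of $V$ are $O(\mu)$, we also have the deterministic bound
\begin{equation}\label{HS}
\|K_{\Omega\cup\Lambda,\,\Omega\cup\Lambda}\|_2\le C\mu\log m .
\end{equation}

\begin{lem}\label{SHELL}
Let $Q=K_{\Omega\Lambda}J_\Lambda^{-1}K_{\Lambda\Omega}$. Then
$$\E\|K_{\Lambda\Lambda}\|^4+\E\|Q\|_2^2\le C\mu^4m^{-1/2}\log^4m .$$
\end{lem}

\begin{proof}
We bound $\|K_{\Lambda\Lambda}\|^4$ by $\Tr K_{\Lambda\Lambda}^4$. Both quantities are then polynomials of degree four in $X$. By Proposition \ref{MOMENTS}, replacing $X$ by $Y$ changes their expectations by $O(\mu^4p^{-1/2}\log^4m)$, and $p\ge m$.

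The product $Y_{k_1k_2}Y_{k_2k_3}Y_{k_3k_4}Y_{k_4k_1}$ has mean zero unless $k_1=k_3$ or $k_2=k_4$. So for $Y$ the trace has expectation $O(\mu^4m^{-1}\log^2m)$. Also, for $k,l\in\Omega$,
$$\E\Big(\sum_{x\in\Lambda}\frac{Y_{kx}Y_{xl}}{D_x}\Big)^2\le C\sum_{x\in\Lambda}D_x^{-2}+\Big(\sum_{x\in\Lambda}D_x^{-1}\Big)^2\le\frac Cm .$$
Summing against the weights $(1+|k|)^{-1}(1+|l|)^{-1}$ gives the bound for $Q$.
\end{proof}

\subsection{Proof of Proposition \ref{REDUCE}}

Put $n_j=n^{2^j}$, $I_j=\{k\in I:|k|\le n_j\}$ and $\Lambda_j=I_{j+1}\setminus I_j$. Let $j_*$ be the least index with $n_{j_*}\ge L/2$. Put $\delta_j=n_j^{-1/16}$, and let $Q_j$ be the matrix $Q$ of the shell $\Lambda_j$. Let $\Lambda'=\{\mu^{10}<|k|\le n\}$. By Lemma \ref{SHELL} and Markov's inequality, with probability $1-o(1)$ we have
\begin{equation}\label{GOOD}
\|K_{\Lambda_j\Lambda_j}\|\le\delta_j,\quad\|Q_j\|_2\le\delta_j\quad(0\le j<j_*),\qquad\|K_{\Lambda'\Lambda'}\|\le\tfrac1{10}.
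\end{equation}
We may also assume $|k_0|\ge p^{1/2}$, since $k_0$ is uniform in $I$. The rest of the argument is deterministic and uniform in $\tau$.

Let $K^\tau$ be obtained from $K$ by multiplying the entries outside $I_0\times I_0$ by $\tau$. Since $|D_*|\ge p^{1/2}/2$, we may eliminate the index $*$ from $D+V^\tau$ by a Schur complement. This changes the other entries by $O(\mu^2p^{-1/2})$. Multiplying by $W$ on both sides, we obtain a matrix $J+K^\tau+\Sigma_{j_*}$ on $I$ with
$$\|\Sigma_{j_*}\|_2\le C\mu^3p^{-1/2}\log p\le n_{j_*}^{-1/32}.$$

We now eliminate the shells one at a time. Suppose that the Schur complement on $I_{j+1}$ is $J+K^\tau+\Sigma_{j+1}$, with $\|\Sigma_{j+1}\|_2\le n_{j+1}^{-1/32}=\delta_j$. By (\ref{GOOD}), its block on $\Lambda_j$ is invertible, with inverse $J_{\Lambda_j}^{-1}+O(\delta_j)$ in operator norm. Hence the Schur complement on $I_j$ is $J+K^\tau+\Sigma_j$, where by (\ref{HS})
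$$\Sigma_j=(\Sigma_{j+1})_{I_jI_j}-\tau^2Q_j+O\big(\delta_j\,\mu^2\log^2n_j\big)$$
in Hilbert--Schmidt norm. Since $n_j^{1/32}\ge\mu^{31}$, it follows that $\|\Sigma_j\|_2\le n_j^{-1/32}$. This closes the induction.

On $I_0$ we have $D_k=d_k-u-E+O(n^3/L^2)$. So $D+V^\tau$ is invertible if and only if a matrix of the form
\begin{equation}\label{LAST}
W(H-E)W+\Sigma,\qquad\|\Sigma\|\le2\mu^{-31},
\end{equation}
is invertible on $I_0$.

Assume $\dist(E,\Sp H)\ge1/\mu$. The block of $(W(H-E)W)^{-1}$ on $\{|k|\le\mu^{10}\}$ then has norm at most $2\mu^{11}$. By (\ref{GOOD}), the block of $W(H-E)W$ on $\Lambda'$ has an inverse of norm $O(1)$. The off-diagonal block has norm $O(\mu\log\mu)$ by (\ref{HS}). The block inversion formula now gives $\|(W(H-E)W)^{-1}\|\le\mu^{14}$. Hence (\ref{LAST}) is invertible.

By (\ref{CAYLEY}), $U$ and $U_0\,\mathcal C(V^0)$ therefore have the same number of eigenvalues in the arc corresponding to $[E_1,E_2]$. The block of the latter operator outside $I_0$ is $U_0$, which has no eigenvalue in that arc. Its block on $I_0$ differs in norm from $e^{2\pi i(\theta+H/L)}$ by $O(\mu^2n^2/L^2)=o(1/(\mu L))$. So this block has as many eigenvalues in the arc as $H$ has in $[E_1,E_2]$. \qed

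\section{The random model}\label{MODEL}

In this section $\la\to\infty$, $n=\lceil\la^{1000}\rceil$, and matrices are indexed by $|k|\le n$. We let $b=\diag(b_k)$ be any deterministic matrix with $|b_k-k|\le2\la$.

\begin{prop}\label{UNIV}
The eigenvalue process of $b+\la Y$ converges in distribution to $\Sine$, uniformly in $b$.
\end{prop}

Put $\ep=1/200$. We call an event {\em overwhelming} if it fails with probability $O(\la^{-q})$ for every $q$.

\subsection{The local law}

Let $Z$ be a real symmetric matrix whose entries are independent up to symmetry, centered and uniformly subgaussian. Suppose that its off-diagonal entries have a common variance $\sigma^2\in[1/2,1]$. For $z=E+iy$ put
$$G(z)=(b+\la Z-z)^{-1},\qquad g(z)=\Tr G(z),\qquad g_0(z)=\int_{-n}^n\frac{dx}{x-z}.$$

\begin{lem}\label{LOCAL}
With overwhelming probability, for all $|E|\le n/2$ and $\la^{10\ep}\le y\le30n$,
$$|g(z)-g_0(z)|\le C\la^{-4\ep},\qquad|G_{kk}(z)|\le\frac C{|k-E|+\la^2}.$$
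\end{lem}

\begin{proof}
For $|E|\le2n/3$ and $0<y\le31n$ we have $|g_0|\le C$, $|g_0'|\le C/n$ and $\Im g_0\ge c$, for some $c>0$.

Let $G^{(k)}$ be the resolvent of the minor without the index $k$. Interlacing gives $|\Tr G^{(k)}-g|\le\pi/y$, and we have $\|G^{(k)}\|_2^2=y^{-1}\Im\Tr G^{(k)}$. Apply Schur's formula, and apply the Hanson--Wright inequality \cite{RV} to the $k$-th row of $Z$. Using a net of mesh $n^{-10}$ in $z$, we find that with overwhelming probability, for all $k$ and $z$,
$$G_{kk}^{-1}=k-w+\Upsilon_k,\qquad w=z+\sigma^2\la^2g,$$
where
$$|\Upsilon_k|\le C\la^{1+\ep}+C\la^{2+\ep}\big((1+|g|)/y\big)^{1/2}.$$

Suppose that $|g-g_0|\le c/2$ at the point $z$. Then $\Im w\ge c\la^2/4$, $|w-z|\le C\la^2$ and $|\Upsilon_k|\le C\la^{2-4\ep}$. This gives the bound for $G_{kk}$. Summing over $k$, it also gives
$$g=\sum_k\frac1{k-w}+O\Big(\la^{2-4\ep}\sum_k|k-w|^{-2}\Big)=g_0(w)+O(\la^{-4\ep}).$$
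Since $g_0(w)=g_0(z)+O(\la^2/n)$, the supposition improves to $|g-g_0|\le C\la^{-4\ep}$.

At $y=30n$ the supposition follows from the resolvent identity and the overwhelming bound $\|Z\|_2\le\la^\ep n$. Continuity in $y$ completes the proof.
\end{proof}

\subsection{Matrices with a Gaussian component}

The entries of $Y$ are symmetric, with variance $1$ and fourth cumulant $-\sum c_r^4\in[-1,0)$. Let $\zeta$ be a symmetric three-point variable with
$$\E\zeta^2=1,\qquad\E\zeta^4=3-\tfrac{16}9\sum_rc_r^4>1 .$$
Let $Z$ have independent entries distributed as $\frac{\sqrt3}2\zeta$ off the diagonal and as $\zeta/\sqrt2$ on it. Put $Y'=Z+\frac12\mathcal W$, where $\mathcal W$ is an independent GOE matrix with off-diagonal variance $1$. The moments of $Y'$ and $Y$ agree through order four off the diagonal, and through order three on it.

We use the following case of \cite[Theorem 2.2]{LSY}. Fix $\delta,c,C>0$, and let $N^{-1}\le y_0$ and $N^\delta y_0\le E_0\le N^{-\delta}$. Let $H_0$ be a deterministic real symmetric $N\times N$ matrix with $\|H_0\|\le N^C$ and
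$$c\le\Im N^{-1}\Tr(H_0-z)^{-1}\le C\qquad(|\Re z|\le E_0,\ y_0\le\Im z\le10).$$
Let $N^\delta y_0\le t\le N^{-\delta}E_0^2$. Let $m(z)$ be the unique solution in the upper half plane of $m=N^{-1}\Tr(H_0-z-tm)^{-1}$, and put $\varrho=\pi^{-1}\Im m(i0)$. Then the correlation functions of the eigenvalues of $N\varrho\,(H_0+\sqrt{t/N}\,\mathcal W)$ converge weakly to those of $\Sine$.

Condition on $Z$, and take
$$N=2n+1,\quad H_0=\frac{b+\la Z}N,\quad t=\frac{\la^2}{4N},\quad y_0=\frac\la N,\quad E_0=N^{-1/4},$$
with $\delta=10^{-4}$. The hypotheses hold with overwhelming probability by Lemma \ref{LOCAL}.

To compute $\varrho$, note that for $0<y\le1$ the number $m(iy/N)$ is the fixed point of $w\mapsto g(iy+\la^2w/4)$. By Lemma \ref{LOCAL}, this map sends the disc $|w-i\pi|\le1$ into a disc of radius $o(1)$ about $i\pi$. So it has a fixed point there, and $\varrho\to1$.

The process $\Sine$ is determined by its correlation functions. Hence Proposition \ref{UNIV} holds with $Y'$ in place of $Y$.

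\subsection{Comparison}

Let $0\le f\in C_c^\infty(\R)$. It remains to show that $\E\exp(-\Tr f(b+\la Y))$ changes by $o(1)$ when $Y$ is replaced by $Y'$. We replace the entries one at a time. Lemma \ref{LOCAL} applies uniformly to all the intermediate matrices.

We shall use that $y\Im G_{kk}(E+iy)$ increases with $y$. Put $y_1=\la^{-11\ep}$, and let $f_1$ be the convolution of $f$ with the Poisson kernel at height $y_1$. Then $|f-f_1|(x)\le Cy_1/(1+x^2)$. So with overwhelming probability the traces of $f$ and $f_1$ differ by at most $Cy_1\Im g(i)\le C\la^{-\ep}$. We may thus work with
$$\Phi=\exp\Big(-\frac1\pi\int f(E)\,\Im g(E+iy_1)\,dE\Big)\in[0,1].$$

Put $\gamma_k=(|k|+\la^2)^{-1}$. We have
$$\frac1{|x-E-iy_1|}\le C\sum_{j\ge0}\Im\frac1{x-E-i2^jy_1}.$$
Combine this with the spectral theorem, the Cauchy--Schwarz inequality and Lemma \ref{LOCAL}. With overwhelming probability, for all $E$ in the support of $f$,
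\begin{equation}\label{GKL}
|G_{kl}(E+iy_1)|\le\la^{22\ep}\sqrt{\gamma_k\gamma_l}.
\end{equation}
Since $\gamma_k\le\la^{-2}$, the resolvent identity shows that (\ref{GKL}) persists, up to a factor $2$, when one entry of the random matrix is changed by at most $\la^\ep$. The identity $\sum_l|G_{kl}|^2=y_1^{-1}\Im G_{kk}$ then gives $|(G^2)_{kl}|\le2\la^{33\ep}\sqrt{\gamma_k\gamma_l}$.

The $j$-th derivative of $g$ in the entry $(k,l)$ is $\la^j$ times a sum of products of one entry of $G^2$ and $j-1$ entries of $G$. In each product, $k$ and $l$ both occur $j$ times as indices. Hence
$$|\partial_{kl}^j\Phi|\le C\big(\la^{1+33\ep}\sqrt{\gamma_k\gamma_l}\,\big)^j,\qquad1\le j\le5 .$$
Off the overwhelming event these derivatives are bounded by a power of $\la$.

At each replacement, expand $\Phi$ about the value $0$ of the entry. The terms with matching moments cancel. The total error is at most
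$$C\la^{5+170\ep}\sum_{k,l}(\gamma_k\gamma_l)^{5/2}+C\la^{4+136\ep}\sum_k\gamma_k^4+o(1).$$
The two sums are $O(\la^{-6})$, so the error tends to zero. This proves Proposition \ref{UNIV}. \qed

\section{Completion of the proofs}\label{PROOFS}

\subsection{Proof of Theorem \ref{MAIN}}

(i) Take $\mu=\la$ in Proposition \ref{REDUCE}, and condition on $u$. Let $0\le f\in C_c^\infty(\R)$. The function $\Psi=\exp(-\Tr f(H))$ depends on $d\le\la^{2001}$ of the variables $X^{(r)}_{kl}$. Its Lipschitz constant in each is at most $\ell=\la^{1002}$. Since $d^3\ell^2\le(\log p)^{0.81}$, Corollary \ref{TRANSFER} allows us to replace $X$ by $Y$. By Proposition \ref{UNIV} with $b_k=d_k-u$, the process $\Sp H$ converges in distribution to $\Sine$.

In particular, for each fixed $E$ we have $\dist(E,\Sp H)\ge1/\la$ with probability tending to one. By Proposition \ref{REDUCE}, the counts of $\Xi_p$ in any finite family of intervals have the same limit law as those of $\Sp H$. Hence $\Xi_p$ converges to $\Sine$.

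The probability that $\Xi_p$ has no point in $[0,x]$ is
$$\frac1L\sum_{j=1}^{L+1}\big(L(\theta_{j+1}-\theta_j)-x\big)_+ .$$
These functions of $x$ converge to the gap probability of $\Sine$. So their second derivatives converge as measures on $(0,\infty)$ to the Gaudin--Mehta law. That law has mass one, and the assertion on spacings follows.

(ii) Let $\mu\to\infty$ so slowly that $\la n\to0$. Then $H=\diag(d_k-u)+o(1)$ in norm. Since $u$ is uniform in $[0,M)$, Proposition \ref{REDUCE} gives the result. \qed

\subsection{Proof of Theorem \ref{FIXED}}

Here $\la=\frac12p^{-1/2}$. Take $u=0$ and suppose $\chi(a)\ne1$. We use the homotopy of \S\ref{WINDOW} with $I_0=\{0,\dots,M-1\}$, which indexes the eigenspace of $U_0$ for $\chi(a)$. Let $X_0$ be the block of $X$ on $I_0$, and let $x_1\le\dots\le x_M$ be its eigenvalues. They are $O(M)$.

Let $E=\la y$ with $y=O(M)$, avoiding the poles of $D$. We have $\sum_{k\notin I_0}|D_k|^{-1}=O(\log p)$, and all entries of $V^\tau$ are $O(\la)$. So the block of $D+V^\tau$ outside $I_0$ is invertible by a Neumann series. The Schur complement on $I_0$ is
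$$\la\big(X_0-y+O(M\la\log p)\big),$$
which is invertible if $\dist(y,\Sp X_0)\ge p^{-1/3}$. By (\ref{CAYLEY}), $U$ has a cluster of $M$ consecutive eigenphases
$$\theta+\la L^{-1}\big(x_j+O(Mp^{-1/3})\big),\qquad1\le j\le M .$$
The clusters for different values of $\chi(a)$ are disjoint, and together they contain all but $M+1$ eigenphases. So all but a proportion $o(1)$ of the triples of consecutive eigenphases lie in a single cluster.

Let $f\in C_c^\infty((0,\infty)^2)$, and put
$$\Psi=\frac1M\sum_{j=1}^{M-2}f\big(\sqrt M(x_{j+1}-x_j),\sqrt M(x_{j+2}-x_{j+1})\big).$$
Up to $o(1)$, the expectation $\E\Psi(X)$ is the average of $f$ over all pairs of consecutive spacings of $U$, multiplied by $L\sqrt M/\la$. Corollary \ref{TRANSFER} applies with $d\le RM^2$ and $\ell=O(\sqrt M)$. So we may replace $X_0$ by the corresponding block of $Y$, which is a Wigner matrix with bounded entries.

For such matrices, the joint law of finitely many consecutive rescaled gaps at any bulk index is asymptotically the same as for the GOE \cite[Theorem 2.2]{EY1}. Hence the empirical law of the rescaled pairs has the same limit as for the GOE. This limit is a probability measure on $(0,\infty)^2$, namely a mixture of dilations of the law of two consecutive spacings of $\Sine$. Taking ratios removes the dilations. \qed

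\begin{rem}
The same proofs apply to odd functions, where the exceptional vectors $\phi_1,\phi_*$ are absent. The bound $\la\le(\log p)^{c_0}$ comes from Corollary \ref{TRANSFER}. A position in the spectrum carries only about $\log p$ bits, so it cannot make the entries of a much larger window independent. A shear of fixed strength will require a different argument.
\end{rem}

\section{Appendix}

We prove Corollary \ref{PRIMES}. Note that $M$ is at most the index of $\langle a\rangle$ in $\F_p^\times$.

\subsection{Proof of (a)}

We follow the argument of Gupta and Murty \cite{GM} and Heath-Brown \cite{He}. Take $17$ distinct real quadratic fields. Let $a_i$ generate the units of norm one in the $i$-th field, modulo $\pm1$. The $a_i$ are multiplicatively independent, since the Galois group of the compositum acts on them through distinct characters. It suffices to show that some $a_i$ has bounded index at infinitely many split primes, because a hyperbolic matrix with that eigenvalue field has eigenvalue $\pm a_i^j$ for some $j\ne0$.

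Let $q$ be an even common multiple of the discriminants. Primes $p\equiv1$ mod $q$ split completely in the compositum, and we reduce modulo a prime above $p$. The linear sieve and the Bombieri--Vinogradov theorem \cite{HR} give $\gg x/\log^2x$ such primes $p\le x$ for which $(p-1)/q$ has no prime factor below $x^{1/5}$. For these primes $(p-1)/q$ has at most four prime factors.

Suppose that at such a prime no $a_i$ has index dividing $q$. Then five of the $a_i$ have indices divisible by the same large prime, so they lie in a subgroup of order at most $x^{4/5}$. By the pigeonhole principle, $p$ divides the norm of a nonzero algebraic integer $\prod a_i^{j_i}-1$, where the product has five factors and $|j_i|\le x^{4/25}$. There are $O(x^{4/5})$ such integers, and each norm has $O(x^{4/25})$ prime factors. This accounts for only $O(x^{24/25})$ primes. At each of the remaining primes, some $a_i$ has index dividing $q$. \qed

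\subsection{Proof of (b)}

Kurlberg \cite{Ku} proved under GRH that, for any function $h$ tending to infinity, the order of $A$ mod $p$ exceeds $p/h(p)$ for a set of primes of density one. Taking $h(p)=\log\log p$ gives the first assertion.

Now fix $j$, and let $\alpha$ be a real eigenvalue of $A$. The primes which split completely in $\mathbb Q(\alpha^{1/j},e^{\pi i/j})$ have positive density, and at all but finitely many of them $j$ divides $M$. So there are arbitrarily large admissible primes with $j\le M\le\log\log p$. Letting $j\to\infty$ gives the second assertion. \qed

\begin{thebibliography}{KMW}

\bibitem[BO]{BO} M. Basilio de Matos and A. M. Ozorio de Almeida, Quantization of Anosov maps, Ann. Phys. 237 (1995), 46--65.

\bibitem[Be]{Be} L. Benigni, Eigenvectors distribution and quantum unique ergodicity for deformed Wigner ensemble, Ann. Inst. H. Poincar\'e Probab. Stat. 56 (2020), 2822--2867.

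\bibitem[BGS]{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, Characterization of chaotic quantum spectra and universality of level fluctuation laws, Phys. Rev. Lett. 52 (1984), 1--4.

\bibitem[DGI]{DGI} M. Degli Esposti, S. Graffi and S. Isola, Classical limit of the quantized hyperbolic toral automorphisms, Comm. Math. Phys. 167 (1995), 471--507.

\bibitem[EY1]{EY1} L. Erd\H os and H.-T. Yau, Gap universality of generalized Wigner and $\beta$-ensembles, J. Eur. Math. Soc. 17 (2015), 1927--2036.

\bibitem[EY2]{EY2} L. Erd\H os and H.-T. Yau, {\it A dynamical approach to random matrix theory}, Courant Lecture Notes 28, AMS, 2017.

\bibitem[FGP]{FGP} S. Fishman, D. R. Grempel and R. E. Prange, Chaos, quantum recurrences, and Anderson localization, Phys. Rev. Lett. 49 (1982), 509--512.

\bibitem[GM]{GM} R. Gupta and M. R. Murty, A remark on Artin's conjecture, Invent. Math. 78 (1984), 127--130.

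\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, {\it Sieve methods}, Academic Press, 1974.

\bibitem[HB]{HB} J. H. Hannay and M. V. Berry, Quantization of linear maps on a torus: Fresnel diffraction by a periodic grating, Physica D 1 (1980), 267--290.

\bibitem[He]{He} D. R. Heath-Brown, Artin's conjecture for primitive roots, Quart. J. Math. 37 (1986), 27--38.

\bibitem[Ka1]{Ka1} N. M. Katz, {\it Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, Princeton, 1988.

\bibitem[Ka2]{Ka2} N. M. Katz, {\it Convolution and equidistribution: Sato--Tate theorems for finite-field Mellin transforms}, Ann. of Math. Studies 180, Princeton, 2012.

\bibitem[Kea]{Kea} J. P. Keating, The cat maps: quantum mechanics and classical motion, Nonlinearity 4 (1991), 309--341.

\bibitem[KM]{KM} J. P. Keating and F. Mezzadri, Pseudo-symmetries of Anosov maps and spectral statistics, Nonlinearity 13 (2000), 747--775.

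\bibitem[KMW]{KMW} W. Kim, J. Marklof and M. Welsh, Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori, arXiv:2601.03209.

\bibitem[Ku]{Ku} P. Kurlberg, On the order of unimodular matrices modulo integers, Acta Arith. 110 (2003), 141--151.

\bibitem[KR1]{KR1} P. Kurlberg and Z. Rudnick, Hecke theory and equidistribution for the quantization of linear maps of the torus, Duke Math. J. 103 (2000), 47--77.

\bibitem[KR2]{KR2} P. Kurlberg and Z. Rudnick, On the distribution of matrix elements for the quantum cat map, Ann. of Math. 161 (2005), 489--507.

\bibitem[LSY]{LSY} B. Landon, P. Sosoe and H.-T. Yau, Fixed energy universality of Dyson Brownian motion, Adv. Math. 346 (2019), 1137--1332.

\bibitem[Mo]{Mo} J. Moy, Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.

\bibitem[RP]{RP} N. Rosenzweig and C. E. Porter, ``Repulsion of energy levels'' in complex atomic spectra, Phys. Rev. 120 (1960), 1698--1714.

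\bibitem[RV]{RV} M. Rudelson and R. Vershynin, Hanson--Wright inequality and sub-gaussian concentration, Electron. Commun. Probab. 18 (2013), no. 82.

\bibitem[Ru]{Ru} Z. Rudnick, GOE statistics on the moduli space of surfaces of large genus, Geom. Funct. Anal. 33 (2023), 1581--1607.

\bibitem[TV]{TV} T. Tao and V. Vu, Random matrices: universality of local eigenvalue statistics, Acta Math. 206 (2011), 127--204.

\bibitem[Z1]{Z1} S. Zelditch, Index and dynamics of quantized contact transformations, Ann. Inst. Fourier 47 (1997), 305--363.

\bibitem[Z2]{Z2} S. Zelditch, Quantum maps and automorphisms, in {\it The breadth of symplectic and Poisson geometry}, Progr. Math. 232, Birkh\"auser, 2005, 623--654.

\end{thebibliography}

\end{document}
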